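\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\title{On the representation of transversal matroids\\ in almost polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A transversal matroid is represented by a random matrix with the right zero pattern. Finding such a matrix efficiently without randomness is a long-standing problem, with applications to secret sharing and to algorithms. For matroids on $N$ elements, the best known methods take time $N^{O(\log N)}$. This is reduced here to $N^{O((\log\log N)^2)}$, and to polynomial time if the rank is at most $N^{1/(\log\log N)^2}$. The representations are over the rationals and over all sufficiently large prime fields. The construction also applies to gammoids, and to multi-uniform matroids given by a rational representation of their polymatroid. It is based on an explicit hitting set of almost polynomial size for symbolic matrices with rank one coefficients in characteristic zero.
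\end{abstract}

\section{Introduction}

Many matroids are known to be representable because they can be obtained by placing vectors in general position in prescribed subspaces. Given subspaces $V_1,\dots,V_N$ of a vector space, take a generic vector in each of them. By Rado's theorem, the vectors indexed by a set $I$ are independent if and only if $\dim\sum_{e\in J}V_e\ge|J|$ for all $J\subseteq I$. The resulting matroid is said to be \emph{induced\/} by the subspaces. Transversal matroids are the ones induced by coordinate subspaces. Can the generic vectors be replaced with explicit ones by an efficient deterministic algorithm? The difficulty is that exponentially many determinants have to be nonzero at the same time.

Ball, Padr\'o, Weiner and Xing~\cite{BPWX} point to this open problem for transversal matroids, and they solve it for matroids with two clonal classes. Their motivation is secret sharing, since a representation of a matroid over a finite field gives ideal schemes for its ports~\cite{Bri89}. Ideal multipartite access structures are ports of multi-uniform matroids, and such a matroid is induced by any representation of the polymatroid on its clonal classes, each subspace being repeated once for every element in its class. Making this construction efficient was posed as a problem in~\cite[Open Problem~6.9]{FMP}. For gammoids, the question has also been studied in parameterized complexity~\cite{GLMPSZ,KK,LMPSZ}.

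In this work, we prove that all matroids induced by rational subspaces can be represented deterministically in almost polynomial time. The main result (Theorem~\ref{st:main}) concerns matrices
\[
A(x)=A_0+x_1A_1+\cdots+x_nA_n,\qquad \rk A_i\le1\quad(1\le i\le n).
\]
We construct in time $n^{O((\log\log n)^2)}$ polynomials $f_1,\dots,f_n\in\Z[t]$ such that the substitution $x_i=f_i(t)$ preserves the rank of every such matrix over every field of characteristic zero. The best previous bound was $n^{O(\log n)}$, even for the matrices of bipartite graphs. Representations of induced matroids follow in Theorem~\ref{st:rep}, and those of transversal matroids and gammoids in Corollary~\ref{st:trans}. The running time is polynomial if the ambient dimension is at most $N^{1/(\log\log N)^2}$ (Corollary~\ref{st:lowrank}). We do not obtain polynomial time in general, and the method does not apply to fields of small characteristic.

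More specifically, we say that a substitution has \emph{strength\/} $m$ if it loses at most one unit of rank for every $m$ variables in the matrix. The goal is strength larger than $n$. Because the definition applies to all matrices, it forces the lost rank to be recoverable in many different ways (Proposition~\ref{st:layers}). It follows that almost all of it can be recovered inside a pseudorandom set containing little more than a fraction $1/m$ of the variables (Theorem~\ref{st:sample}). A second copy of the substitution on that set nearly squares the strength. Therefore, $O(\log\log n)$ steps of this kind are enough.

\section{Related work}

Polynomial time constructions are known for several special classes. They include the bi-uniform matroids~\cite{BPWX}, the matroids of hierarchical and compartmented secret sharing schemes~\cite{Bri89,CTL,Tas07}, and the lattice path matroids~\cite{Pad}. Like the constructions over prime fields in~\cite{BPWX,Pad,Tas07}, ours produces an integer matrix that can be reduced modulo any given prime above an explicit bound.

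The known general methods rely on the isolating weight functions of Fenner, Gurjar and Thierauf~\cite{FGT} for bipartite matching, which were extended to linear matroid intersection in~\cite{GT}. They give hitting sets of size $n^{O(\log n)}$ for the matrices considered here, in every characteristic. The exponent comes from $\log n$ rounds, each of which doubles a girth parameter at polynomial cost. Our notion of strength plays the role of that parameter. Lokshtanov et al.~\cite{LMPSZ} used isolation to describe a transversal matroid by a collection of linear matroids, and Gurjar et al.~\cite{GLMPSZ} combined these by interpolation into a single representation in quasi-polynomial time. We use interpolation in the same way.

Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT} have recently proved that bipartite matching is in NC. Their method replaces the variables with rectangular matrices, so it does not give a hitting set. Building on it, Koana and Kumabe~\cite{KK} obtain in polynomial time almost multilinear representations of gammoids, in which the elements are mapped to subspaces and the rank function is approximated. They leave open the problem for linear representations.

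Some of our tools have been used before in other contexts. Ranks over $\C$ are estimated through Euclidean norms, after a suitable scaling, in~\cite{BDWY}; see also~\cite{LZ}. Sampling theorems for matroids under full independence are given in~\cite{CLSSW,Kar}. Theorem~\ref{st:sample} requires only approximate pairwise independence, and it produces a whole common basis. Lemma~\ref{st:partition} is a version of the usual expander decomposition~\cite{KVV}.

\section{Read-once matrices}

Logarithms are in base $2$. We fix $n\ge4$ and put $[n]=\{1,\dots,n\}$. We write $a_+=\max\{a,0\}$ and $w(F)=\sum_{i\in F}w_i$, and $1_F$ is the incidence vector of $F$. The letter $\K$ always denotes a field of characteristic zero. The entries of finitely many matrices over $\K$ generate a field that embeds in $\C$, so they can be assumed to be complex when convenient.

A \emph{read-once matrix\/} on $E\subseteq[n]$ over $\K$ is a matrix $A(x)=A_0+\sum_{i\in E}x_iA_i$, of any size, where all the $A_i$ have entries in $\K$ and $\rk A_i\le1$ for $i\in E$. Its minors have degree at most one in each variable. A \emph{curve\/} is a tuple $f\in\Z[t]^n$. It has \emph{size\/} $D$, a positive integer, if each $f_i$ has degree at most $D$ and the absolute values of its coefficients add up to at most $2^D$. It has \emph{strength\/} $m$ if
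\[
\rk A(f(t))\ge\rk A(x)-|E|/m
\]
for every $\K$, every $E\subseteq[n]$ and every read-once matrix on $E$ over $\K$. Here $t$ is an indeterminate over $\K$. The zero curve has strength $1$.

A \emph{system\/} on $E$ is a family $(a_i,b_i)_{i\in E}$ of vectors in $\K^{|E|}$ with $\det(a_i+x_ib_i)_{i\in E}\ne0$. Its \emph{corank\/} at a point is the corank of this square matrix at that point.

\begin{lemma}\label{st:systems}
If every system on every $E\subseteq[n]$ has corank at most $|E|/m$ at $f(t)$, then $f$ has strength $m$.
\end{lemma}

\begin{proof}
Write $A(x)=A_0+G\,\mathrm{diag}(x)\,G'$. At every point, the matrix
\[
\begin{pmatrix}A_0&-G\,\mathrm{diag}(x)\\ G'&I\end{pmatrix}
\]
has rank $|E|+\rk A(x)$. Take a largest square submatrix that is nonsingular over $\K(x)$, and factor out the span of its columns from the first block. This leaves a system on a subset of $E$, whose corank at $f(t)$ bounds the loss of rank.
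\end{proof}

\begin{lemma}\label{st:basic}
Let $z$ be an indeterminate.
\begin{enumerate}
\item Let $A,B$ be matrices of the same size over $\K$. Let $U$ and $C$ be the left and right kernels of $A$, and let $\rho$ be the rank of the form $u^TBc$ on $U\times C$. Then $\rk(A+zB)\ge\rk A+\rho$. If $A$ is square of corank $\kappa$, then $z^{2\kappa-\rho}$ divides $\det(A+zB)$.
\item If all minors of a matrix over $\K[t,z]$ have degree at most $\Delta$ in $t$, then the substitution $z=t^d$ lowers its rank by at most $\Delta/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, assume that $A=\mathrm{diag}(I,0)$. The Schur complement of the upper left block of $A+zB$ is $z(B'+zB'')$, where $B'$ is constant of rank $\rho$ and $B''$ has entries in $\K[[z]]$. Both claims follow. For the second part, take a largest nonsingular square submatrix. If it has corank $\kappa$ at $z=t^d$, then $(z-t^d)^\kappa$ divides its determinant, and hence $\kappa d\le\Delta$.
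\end{proof}

A \emph{fractional basis\/} of a matroid is a convex combination of incidence vectors of bases. It is \emph{$m$-spread\/} if all its entries are at most $1/m$. We need the following known results. The first two parts of Theorem~\ref{st:edmonds} follow from the polymatroid intersection theorem~\cite{Edm}, and the third one is the weight splitting theorem~\cite{Fra}.

\begin{theorem}\label{st:edmonds}
Let $M_1,M_2$ be matroids of rank $\mu$ on $X$, with rank functions $r_1,r_2$.
\begin{enumerate}
\item Every common fractional basis is a convex combination of common bases.
\item There is an $m$-spread common fractional basis if $r_1(F_1)+r_2(F_2)+|Z|/m\ge\mu$ whenever $X$ is the disjoint union of $F_1$, $F_2$ and $Z$.
\item If a common basis $T$ has minimum weight for some integer weight function, then that function is a sum $g+g'$ of integer weight functions such that $T$ is a $g$-minimum basis of $M_1$ and a $g'$-minimum basis of $M_2$.
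\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{GGMS,Gur,KN}]\label{st:scaling}
\mbox{}
\begin{enumerate}
\item Let $w$ be a fractional basis with positive entries of a $\C$-representable matroid with rank $\mu$ and rank function $r$. There are unit vectors $u_i\in\C^\mu$ such that $\sum_iw_iu_iu_i^*=I$ and $\dim\langle u_i:i\in F\rangle\le r(F)$ for all $F$.
\item Let $B_i$ be square complex matrices having a nonsingular linear combination. There are matrices $B_i'$ of the same size such that $\sum B_i'B_i'^*=\sum B_i'^*B_i'=I$ and $\rk\sum y_iB_i'\le\rk\sum y_iB_i$ for all complex vectors $y$.
\end{enumerate}
\end{theorem}

The first part says that the moment map sends the closure of a torus orbit in the Grassmannian onto the base polytope. In the second one, $(B_i')$ is a multiple of a shortest point in the closure of the $SL\times SL$-orbit of $(B_i)$. In both cases, ranks can only drop in the limit.

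Finally, let $\varphi_i$ be the polynomial over $\F_2$ whose coefficients are the binary digits of $i\in[n]$. If $q$ is a power of $2$ and $a$ is uniform in $\F_q$, then
\begin{equation}\label{eq:hash}
\Pr[\varphi_i(a)=\varphi_j(a)]\le(\log n)/q\qquad(i\ne j).
\end{equation}

\section{Repair sets}

Throughout this section, $f$ is a curve of strength $m$. We consider a system on $E$ over $\K$ and put $v_i=a_i+f_i(t)b_i$. For $S\subseteq E$, let $\mathcal B(S)$ consist of the vectors $b_i$ with $i\in S$ and $v_i$ with $i\notin S$. We call $S$ a \emph{repair set\/} if $\mathcal B(S)$ is a basis over $\K(t)$. Repair sets exist because
\begin{equation}\label{eq:expand}
0\ne\det(v_i+y_ib_i)_{i\in E}=\sum_{S\subseteq E}\det\mathcal B(S)\prod_{i\in S}y_i.
\end{equation}
The corank of the system at $f(t)$ is at most the size of any repair set.

The next lemma is proved by applying the definition of strength to a matrix that has few variables and is not the one we started with.

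\begin{lemma}\label{st:spread}
Let $H$ be a square matrix of corank $\nu$ whose columns are the vectors $v_i$ with $i$ in some $E'\subseteq E$, together with some vectors over $\K$. Let $U$ and $C$ be its left and right kernels. Let $M_1$ and $M_2$ be the matroids on $E'$ represented by the linear forms $c\mapsto c_i$ on $C$ and $u\mapsto u^Tb_i$ on $U$, respectively. If they have a common independent set $T$ of size $\nu$, then they have an $m$-spread common fractional basis.
\end{lemma}

\begin{proof}
Let $E'$ be the disjoint union of $F_1$, $F_2$ and $Z$. The subspaces
\[
C'=\{c\in C:c_i=0\text{ for }i\in F_1\},\qquad U'=\{u\in U:u^Tb_i=0\text{ for }i\in F_2\}
\]
have codimensions $r_1(F_1)$ and $r_2(F_2)$. The form $\sum_{i\in T}c_i\,u^Tb_i$ is nondegenerate on $U\times C$, so its rank on $U'\times C'$ is at least $d=\nu-r_1(F_1)-r_2(F_2)$. Only the terms with $i\in T\cap Z$ contribute there.

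Let $A(x)$ have the columns $a_i+x_ib_i$ for $i\in Z$, both $a_i$ and $b_i$ for $i\in F_2$, and the additional columns of $H$. This is a read-once matrix on $Z$ over $\K$. The left kernel of $A(f)$ contains $U'$. Every $c\in C'$ gives a vector in the right kernel of $A(f)$ with the same coordinates on $Z$. By Lemma~\ref{st:basic},
\[
\rk A(x)\ge\rk A(f+z1_{T\cap Z})\ge\rk A(f)+d.
\]
Since $f$ has strength $m$, we have $d\le|Z|/m$. Now apply Theorem~\ref{st:edmonds}.
\end{proof}

\begin{proposition}\label{st:layers}
There is a partition $E=E_0\cup E_1$ with the following property. For every repair set $S$ of minimum size and every $X\in\{E_0,E_1\}$, there are two $\C$-representable matroids of rank $|S\cap X|$ on $X$ such that
\begin{enumerate}
\item they have an $m$-spread common fractional basis, and
\item $(S\setminus X)\cup T$ is a repair set of minimum size for every common basis $T$.
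\end{enumerate}
In particular, the minimum size of a repair set is at most $|E|/m$.
\end{proposition}

\begin{proof}
Consider the vector matroid on the $2|E|$ labelled vectors $v_i,b_i$, and the partition matroid that allows one vector from each pair. Their common bases correspond to the repair sets. Give weight $0$ to $v_i$ and weight $1$ to $b_i$. Take a minimum repair set $S_0$, split the weight as $g+g'$ according to Theorem~\ref{st:edmonds}, and put $h_i=-\min\{g'(v_i),g'(b_i)\}$. Assign \emph{level\/} $h_i$ to $v_i$ and level $h_i+1$ to $b_i$. The level of a vector is at least its $g$-weight, with equality on $\mathcal B(S_0)$. Hence $\mathcal B(S_0)$ is a basis of minimum total level in the vector matroid. The total level of $\mathcal B(S)$ is $|S|+\sum h_i$, so the same holds for all minimum repair sets.

For $\theta\in\Z$, let $X_\theta=\{i:h_i=\theta\}$ and let $W_\theta$ be spanned by all the vectors of level at most $\theta$. By the greedy algorithm, every minimum repair set $S$ satisfies, for all $\theta$,
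\begin{equation}\label{eq:layer}
\{v_i:i\in X_\theta\setminus S\}\cup\{b_i:i\in X_{\theta-1}\cap S\}\ \text{ is a basis of }W_\theta/W_{\theta-1}.
\end{equation}
Conversely, a set satisfying all these conditions is a repair set. By counting vectors in~(\ref{eq:layer}) and induction on $\theta$, the number $\nu_\theta=|S\cap X_\theta|$ is the same for all minimum repair sets.

Fix $S$ and $\theta$. Let $H$ have the columns $b_i$ for $i\in S\setminus X_\theta$ and $v_i$ for all other $i$. It contains all the vectors of $\mathcal B(S)$ except $\nu_\theta$ of level $\theta+1$. Its other columns lie in $W_\theta$, which is spanned by the vectors of $\mathcal B(S)$ of level at most $\theta$. Therefore, $H$ has corank $\nu_\theta$.

Let $M_1,M_2$ be the matroids defined from $H$ in Lemma~\ref{st:spread}, and let $T$ be a set of $\nu_\theta$ of their elements. Then $T$ is independent in $M_1$ if and only if the columns of $H$ outside $T$ form a basis of its column space. It is independent in $M_2$ if and only if the vectors $b_i$ with $i\in T$ form a basis modulo that space. Thus, $T$ is independent in both if and only if $(S\setminus X_\theta)\cup T$ is a repair set. This holds for $T=S\cap X_\theta$. Whenever it holds, that repair set has minimum size, so it has $\nu_\theta$ elements in $X_\theta$ and $T\subseteq X_\theta$. By Lemma~\ref{st:spread} and the first part of Theorem~\ref{st:edmonds}, the restrictions of $M_1$ and $M_2$ to $X_\theta$ have rank $\nu_\theta$ and an $m$-spread common fractional basis.

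Let $E_0$ and $E_1$ be the unions of the sets $X_\theta$ with $\theta$ even and odd, respectively, and take the direct sums of those restrictions. Condition~(\ref{eq:layer}) involves only one set $X_\theta$ of each parity. Hence the replacements can be made simultaneously in all the sets of the same parity. The last claim follows from $|S\cap X|\le|X|/m$.
\end{proof}

\section{Common bases in pseudorandom sets}

This section is devoted to the following result.

\begin{theorem}\label{st:sample}
Let $M_1,M_2$ be $\C$-representable matroids of rank $\mu$ on $X\subseteq[n]$ with an $m$-spread common fractional basis $w$. Let $s\ge\log n$ be an integer, and let $R$ be a random subset of $X$ with
\[
\Pr[i\in R]=\delta,\qquad\Pr[i,j\in R]\le(1+\epsilon)\delta^2\quad(i\ne j),
\]
where $\epsilon\ge0$ and $\epsilon+1/(\delta m)\le s^{-10}$. Then
\[
\Ex\min_T|T\setminus R|\le16\mu/s,
\]
where $T$ ranges over the common bases.
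\end{theorem}

We can assume that $\mu\ge1$ and, after deleting elements, that all $w_i$ are positive. Let $u_i$ and $u_i'$ be the unit vectors given by Theorem~\ref{st:scaling} for $M_1$ and $M_2$. Put
\[
P_{ij}=w_j|u_i^*u_j|^2,\quad P'_{ij}=w_j|u_i'^*u_j'|^2,\quad W_{ij}=w_i(P_{ij}+P'_{ij}),\quad\omega_{ijk}=w_iP_{ij}P'_{ik}.
\]
The rows of $P$ and $P'$ add up to $1$, and both $w_iP_{ij}$ and $w_iP'_{ij}$ are symmetric in $i,j$. Hence each of the three marginals of $\omega$ is $w$. For a real vector $g$, define $V(g)=\sum_{i,j}W_{ij}|g_i-g_j|$. All such sums are over ordered tuples. The objects in the next two lemmas do not depend on $R$.

\begin{lemma}\label{st:partition}
There is an equivalence relation $\sim$ on $X$ such that $\sum_{i\not\sim j}W_{ij}\le\mu/s^2$ and, for every $g\in\Z^X$, there is $\bar g\in\Z^X$, constant on each class, with $\sum_iw_i|g_i-\bar g_i|\le s^3V(g)$.
\end{lemma}

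\begin{proof}
Choose the relation that minimizes
\[
\sum_{i\not\sim j}W_{ij}-s^{-3}\sum_Yw(Y)\log\frac{\mu}{w(Y)},
\]
where $Y$ ranges over the classes. The value for a single class is $0$, and the second sum is at most $\mu\log n\le\mu s$. This proves the first claim.

Splitting a class into $Y',Y''$ increases the second sum by at least $\min\{w(Y'),w(Y'')\}$. Therefore, this minimum is at most $2s^3\sum_{i\in Y',j\in Y''}W_{ij}$. Apply this to the splittings by $g_i\le\theta$ and $g_i>\theta$, and add over all classes and all $\theta\in\Z$. The result is the second claim, with $\bar g$ an integer $w$-weighted median of $g$ on each class.
\end{proof}

Put $V_0(g)=\sum_{i\sim j}W_{ij}|g_i-g_j|$.

\begin{lemma}\label{st:circ}
There are numbers $0\le\omega'_{ijk}\le\omega_{ijk}$, equal to zero unless $i\sim j\sim k$, such that every real vector $\gamma$ satisfies
\[
\sum_{i,j,k}\omega'_{ijk}(1+\gamma_j-\gamma_k)+V_0(\gamma)/s\ge\mu-3\mu/s.
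\]
\end{lemma}

\begin{proof}
The left side is convex in $\gamma$ and affine in $\omega'$, which ranges over a box. By the minimax theorem, we may let $\omega'$ depend on $\gamma$. So it is enough to prove that
\begin{equation}\label{eq:minimax}
\sum_{i\sim j\sim k}\omega_{ijk}(1+\gamma_j-\gamma_k)_+\ge\mu-3\mu/s-V_0(\gamma)/s.
\end{equation}
Let $\psi$ denote truncation to $[-s,s]$. For all real $a,b$,
\[
(1+a+b)_+\ge1+\psi(a)+\psi(b)-(|a|+|b|)/s.
\]
Indeed, if $a,b\ge-s$ then $\psi(a)\le a$ and $\psi(b)\le b$, and otherwise the right side is negative. Take $a=\gamma_j-\gamma_i$ and $b=\gamma_i-\gamma_k$. By symmetry, the sum of $\omega_{ijk}(1+\psi(a)+\psi(b))$ over all triples is $\mu$. The triples not contained in a class have total weight at most $\mu/s^2$, so they contribute at most $(2s+1)\mu/s^2\le3\mu/s$. Over the other triples, the sum of $\omega_{ijk}(|a|+|b|)$ is at most $V_0(\gamma)$. This proves~(\ref{eq:minimax}).
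\end{proof}

In the following, $\|\cdot\|$ is the Frobenius norm.

\begin{lemma}\label{st:exchange}
For $g\in\Z^X$, put $\sigma=\sum_iw_ig_i-\min_Bg(B)$, where $B$ ranges over the bases of $M_1$. For every nonnegative vector $\xi$ and every positive integer $\tau$,
\[
\sum_{i,j}\xi_iw_iP_{ij}\min\{(g_j-g_i)_+,\tau\}\le\sigma+\tau\sqrt\mu\,\Big\|\sum_i(\xi_i-1)w_iu_iu_i^*\Big\|.
\]
In particular, $\sum_{i,j}w_iP_{ij}|g_i-g_j|\le2\sigma$. The same holds for $M_2$, with $P'$ and $u_i'$.
\end{lemma}

\begin{proof}
Let $F_\theta=\{i:g_i\le\theta\}$. By the greedy algorithm, $\sigma=\sum_{\theta\in\Z}(r_1(F_\theta)-w(F_\theta))$. Let $\Pi_\theta$ be the orthogonal projection onto $\langle u_i:i\in F_\theta\rangle$, and put
\[
N_\theta=\Pi_\theta\Big(\sum_{j\notin F_\theta}w_ju_ju_j^*\Big)\Pi_\theta=\Pi_\theta-\sum_{j\in F_\theta}w_ju_ju_j^*,\qquad
\Sigma_\theta=\sum_{\theta-\tau<g_i\le\theta}\xi_iw_iu_iu_i^*.
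\]
The left side of the inequality is $\sum_\theta\tr(\Sigma_\theta N_\theta)$. Moreover, $0\preceq N_\theta\preceq I$ and $\sum_\theta\tr N_\theta\le\sigma$. For a Hermitian matrix $G$, let $\phi(G)$ be the sum of $(\lambda-1)_+$ over its eigenvalues $\lambda$. Then $\tr(\Sigma_\theta N_\theta)\le\tr N_\theta+\phi(\Sigma_\theta)$.

Let $G$ be the Gram matrix of the vectors $\sqrt{\xi_iw_i}\,u_i$. It has the same nonzero eigenvalues as $\Sigma=\sum_i\xi_iw_iu_iu_i^*$. When $\theta$ ranges over a residue class modulo $\tau$, the matrices $\Sigma_\theta$ have the same nonzero eigenvalues as disjoint diagonal blocks of $G$. Since $\phi(G)$ is the maximum of $\tr(\Pi(G-I))$ over all orthogonal projections $\Pi$, the values $\phi(\Sigma_\theta)$ in one residue class add up to at most
\[
\phi(G)=\phi(\Sigma)\le\sqrt\mu\,\|\Sigma-I\|.
\]
Add over the $\tau$ classes. For the second claim, take all $\xi_i=1$ and $\tau$ large.
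\end{proof}

\begin{proof}[Proof of Theorem~\ref{st:sample}]
Fix $R$ and put $\xi=1_R/\delta$. Split the weight $1_{X\setminus R}$ as $g+g'$ according to Theorem~\ref{st:edmonds}, and let $\sigma,\sigma'$ be the corresponding quantities in Lemma~\ref{st:exchange}. Then
\begin{equation}\label{eq:dual}
\min_T|T\setminus R|=\mu-w(R)-\sigma-\sigma'.
\end{equation}
In particular, $\sigma+\sigma'\le\mu$. Since $|g_i-g_j|\le|g'_i-g'_j|+1$, we have $V(g)\le2\sigma+2\sigma'+\mu\le3\mu$.

Let $\gamma$ be the truncation of $g-\bar g$ to $[-s^4,s^4]$, and let $Y=\{j:|g_j-\bar g_j|\ge s^4\}$. Then $V_0(\gamma)\le3\mu$ and $w(Y)\le3\mu/s$. Put $\tau=2s^4+1$. We claim that, if $i\in R$ and $j\sim k$,
\begin{equation}\label{eq:pointwise}
\min\{(g_j-g_i)_+,\tau\}+\min\{(g'_k-g'_i)_+,\tau\}\ge\big(1+\gamma_j-1_Y(j)\big)-\big(\gamma_k+1_R(k)\big).
\end{equation}
Because $g_i+g_i'=0$, the left side is at least $\min\{(1-1_R(k)+g_j-g_k)_+,\tau\}$. If $g_j\ge g_k$, the claim follows from $\gamma_j-\gamma_k\le\min\{g_j-g_k,2s^4\}$. If $g_j<g_k$, then $\gamma_j\le\gamma_k$, and this inequality between integers is strict unless $j\in Y$. Hence the right side is not positive, and the claim holds in this case too.

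Consider
\[
\Delta=\sum_i(\xi_i-1)w_iu_iu_i^*,\qquad e_j=\sum_{i,k}(\xi_i-1)\omega'_{ijk},\qquad e_k'=\sum_{i,j}(\xi_i-1)\omega'_{ijk},
\]
and define $\Delta'$ from the vectors $u_i'$ in the same way as $\Delta$. Multiply~(\ref{eq:pointwise}) by $\xi_i\omega'_{ijk}$ and add. By Lemma~\ref{st:exchange}, the left side is at most $\sigma+\sigma'+\tau\sqrt\mu\,(\|\Delta\|+\|\Delta'\|)$. If each $\xi_i$ were replaced with $1$, the right side would be at least $\mu-6\mu/s-w(Y)-w(R)$, by Lemma~\ref{st:circ}. The two brackets in~(\ref{eq:pointwise}) depend only on $j$ and on $k$, respectively, and their absolute values are at most $s^4+1$. Together with~(\ref{eq:dual}), this gives
\begin{equation}\label{eq:total}
\min_T|T\setminus R|\le\frac{9\mu}s+\tau\sqrt\mu\,(\|\Delta\|+\|\Delta'\|)+(s^4+1)\sum_j(|e_j|+|e'_j|).
\end{equation}

The variances of the $\xi_i$ are at most $1/\delta$ and their covariances are at most $\epsilon$. Therefore,
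\[
\Ex\|\Delta\|^2=\sum_{i,j}\mathrm{Cov}(\xi_i,\xi_j)\,w_iP_{ij}\le\delta^{-1}\sum_iw_i^2+\epsilon\mu\le s^{-10}\mu.
\]
The coefficients of the terms $\xi_i-1$ in $e_j$ do not depend on $R$. They lie between $0$ and $w_iw_j\le w_j/m$, and they add up to at most $w_j$. Hence $\Ex e_j^2\le s^{-10}w_j^2$. The same bounds hold for $\Delta'$ and $e_j'$. The expectation of the right side of~(\ref{eq:total}) is thus at most $9\mu/s+(6s^4+4)\mu/s^5\le16\mu/s$.
\end{proof}

\section{Curves of large strength}

We present two ways to increase the strength of a curve. The first one gains a constant factor and is used only to get started. For a power $q\ge4$ of $2$, let $\Gamma_q$ be the list of the $q^5$ vectors
\[
\big((-1)^{\mathrm{Tr}\,\psi(\varphi_i(a))}\big)_{i\in[n]},
\]
where $a\in\F_q$, $\psi$ is a polynomial of degree at most $3$ over $\F_q$, and $\mathrm{Tr}$ is the trace to $\F_2$.

\begin{lemma}\label{st:signs}
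Let $B_i$, for $i\in E\subseteq[n]$, be matrices of rank at most one over $\K$, and let $\rho$ be the rank of $\sum y_iB_i$ over $\K(y)$. Then some $g\in\Gamma_q$ satisfies
\[
\rk\sum_ig_iB_i\ge\rho/6-|E|\sqrt{(\log n)/q}.
\]
\end{lemma}

\begin{proof}
Put $\eta=|E|\sqrt{(\log n)/q}$. By passing to a submatrix and applying Theorem~\ref{st:scaling}, we can assume that the $B_i$ are complex $\rho\times\rho$ matrices with $\sum B_iB_i^*=\sum B_i^*B_i=I$. Take $a$ uniform in $\F_q$. For $\alpha\in\F_q$, let $H_\alpha$ be the sum of the $B_i$ with $\varphi_i(a)=\alpha$. Write $i\approx j$ if $i\ne j$ and $\varphi_i(a)=\varphi_j(a)$. Then
\[
\sum_\alpha H_\alpha H_\alpha^*-I=\sum_jY_j,\qquad Y_j=\sum_{i\approx j}B_iB_j^*.
\]
Let $C_i$ be the orthogonal projection onto the image of $B_i^*$, so that $B_i=B_iC_i$. The block row formed by the $B_i$ has operator norm $1$, and hence $\|Y_j\|^2\le\sum_{i\approx j}\|C_iB_j^*\|^2$. Since $\sum_{i,j}\|C_iB_j^*\|^2=\sum_i\tr C_i\le|E|$, we obtain $\Ex\sum_j\|Y_j\|\le\eta$ from~(\ref{eq:hash}) and the Cauchy--Schwarz inequality. Each $Y_j$ has rank at most one, so $\|Y_j\|$ is also its trace norm. The same argument applies to the adjoints. We can thus fix $a$ such that the trace norms of $\sum H_\alpha H_\alpha^*-I$ and $\sum H_\alpha^*H_\alpha-I$ add up to at most $2\eta$.

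Let $H$ be a linear combination of the $H_\alpha$ with maximum rank $\rho'$, and let $\Pi,\Pi'$ be the orthogonal projections onto the images of $H$ and $H^*$. By Lemma~\ref{st:basic}, $(I-\Pi)H_\alpha(I-\Pi')=0$, an observation that goes back to Flanders~\cite{Fla}. Hence $\|(I-\Pi)H_\alpha\|^2\le\|H_\alpha\Pi'\|^2$. Adding over $\alpha$ gives $\rho-\rho'\le\rho'+2\eta$, that is, $\rho'\ge\rho/2-\eta$.

Pass to a $\rho'\times\rho'$ submatrix on which $H$ is nonsingular, and apply Theorem~\ref{st:scaling} again, so that $\sum H_\alpha H_\alpha^*=\sum H_\alpha^*H_\alpha=I$. For uniform $\psi$, the signs in $G=\sum_\alpha(-1)^{\mathrm{Tr}\,\psi(\alpha)}H_\alpha$ are uniform and $4$-wise independent. Therefore, $\Ex\tr GG^*=\rho'$ and
\[
\Ex\tr\big((GG^*)^2\big)\le\sum_{\alpha,\alpha'}\big(\|H_\alpha^*H_{\alpha'}\|^2+2\|H_\alpha H_{\alpha'}^*\|^2\big)=3\rho'.
\]
By the Cauchy--Schwarz inequality, $\Ex\rk G\ge\rho'/3$.
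\end{proof}

\begin{proposition}\label{st:slow}
From a curve of strength $m\ge1$ and size $D$, one obtains a curve of strength $24m/23$ and size $D(m\log n)^{O(1)}$.
\end{proposition}

\begin{proof}
Let $f$ be the given curve, and let $q$ be the least power of $2$ with $q\ge144m^2\log n$. Consider a system on $E$ and put $\eta=|E|/m$. Let $\kappa\le\eta$ be its corank at $f(t)$, and let $U,C$ be the left and right kernels there. Let $B_i$ be the form $c_i\,u^Tb_i$ on $U\times C$, and let $\rho$ be the rank of $\sum y_iB_i$ for indeterminates $y_i$. By Lemma~\ref{st:basic}, $z^{2\kappa-\rho}$ divides $\det(v_i+zy_ib_i)$. Hence $2\kappa-\rho\le\eta$, by~(\ref{eq:expand}) and Proposition~\ref{st:layers}. By Lemmas~\ref{st:basic} and~\ref{st:signs}, there is $g\in\Gamma_q$ such that the corank at $f(t)+zg$ is at most
\[
\kappa-(2\kappa-\eta)/6+\eta/12\le11\eta/12.
\]

Enumerate $\Gamma_q$ as $g^{(1)},\dots,g^{(L)}$. Lagrange interpolation gives $\chi\in\Z[t']^n$, of degree less than $L$, with $\chi(j)=(L-1)!\,g^{(j)}$ for all $j$. Specializing $t'$ cannot lower the corank, so every system has corank at most $11\eta/12$ at $f(t)+z\chi(t')$. Put $d=\lceil48m\rceil$, and substitute first $z=t^{dD}$ and then $t'=t^{d^2D}$. By Lemma~\ref{st:basic}, each substitution adds at most $\eta/48$ to the corank. The resulting curve has size $Dd^2L^2$, and it has strength $24m/23$ by Lemma~\ref{st:systems}.
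\end{proof}

The second construction nearly squares the strength. Put $\ell=\max\{100,\lceil\log\log n\rceil\}$.

\begin{proposition}\label{st:fast}
Let $m=2^e$ for an integer $e\ge\ell^2$, and put $s=2^{\lceil e/\ell\rceil}$. From a curve of strength $m$ and size $D$, one obtains a curve of strength $m^2/s^{12}$ and size $D^2m^{26\ell}$.
\end{proposition}

\begin{proof}
Observe that $s\ge2^\ell\ge\log n$ and $2s^{11}\le m$. Fix $J\subseteq\F_m$ with $|J|=2s^{11}$. A \emph{sample\/} is the set
\[
\{i\in[n]:b\,\varphi_i(a)+c\in J\},
\]
where $a,b,c$ are independent and uniform in $\F_m$. By~(\ref{eq:hash}), its intersection with any $X\subseteq[n]$ satisfies the hypotheses of Theorem~\ref{st:sample}, with $\delta=2s^{11}/m$ and $\epsilon=(\log n)/(\delta m)$.

Let $f$ be the given curve, and consider a system on $E$ over $\K$. For $R\subseteq[n]$, form a new system over $\K(y)$ by replacing $a_i$ with $a_i+y_ib_i$ for $i\in R\cap E$, where the $y_i$ are new indeterminates. Let $\mu(R)$ be the minimum size of its repair sets. If $S$ is a repair set of the original system, then $S\setminus R$ is a repair set of the new one, because $\det\mathcal B(S)$ is a coefficient of the relevant determinant.

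Let $R_0,R_1$ be independent samples and let $S$ be a minimum repair set. Use Proposition~\ref{st:layers} and Theorem~\ref{st:sample} to move $S\cap E_0$ into $R_0$ as far as possible. Then apply them to the resulting minimum repair set, with $E_1$ and $R_1$. This shows that
\[
\Ex\,\mu(R_0\cup R_1)\le(16/s)\,\mu(\emptyset).
\]
The curve $f$ has strength $m$ over $\K(y)$ too, so the argument can be repeated for the new system. Adding a second indeterminate to $y_i$ does not change the repair sets. Therefore, the union $R$ of $4\ell$ independent samples satisfies
\[
\Ex\,\mu(R)\le(16/s)^{2\ell}\,\frac{|E|}m\le s^{-\ell}\,\frac{|E|}m\le\frac{|E|}{m^2},\qquad\Ex\,|R\cap E|\le\frac{8\ell s^{11}|E|}m.
\]

Let $R^{(1)},\dots,R^{(L)}$, with $L=m^{12\ell}$, be the outcomes of $R$. Let $\chi_i(z)$ be the product of the factors $z-j$ with $i\notin R^{(j)}$, and consider the point with coordinates
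\begin{equation}\label{eq:square}
f_i(t)+\chi_i(z)f_i(t').
\end{equation}
For each $j$, the columns $v_i+\chi_i(j)y_ib_i$ form a read-once matrix on $R^{(j)}\cap E$ over $\K(t)$, with corank at most $\mu(R^{(j)})$. The substitution $y=f(t')$ adds at most $|R^{(j)}\cap E|/m$ to that corank. By choosing the best $j$, we see that the corank of the system at~(\ref{eq:square}) is at most $(1+8\ell s^{11})|E|/m^2$.

Finally, substitute $t'=t^{Dm^2}$ and then $z=t^{D^2m^4}$. By Lemma~\ref{st:basic}, each substitution adds at most $|E|/m^2$ to the corank. Since $3+8\ell s^{11}\le s^{12}$, the resulting curve has strength $m^2/s^{12}$. It has size $D^2m^4L^2\le D^2m^{26\ell}$.
\end{proof}

\section{Representations of transversal and induced matroids}

\begin{theorem}\label{st:main}
There is a deterministic algorithm that, given $n$, computes a curve $f\in\Z[t]^n$ such that $\rk A(f(t))=\rk A(x)$ for every read-once matrix on $[n]$ over every field of characteristic zero. Both the size $D$ of the curve and the running time are $n^{O((\log\log n)^2)}$. In particular, every such matrix attains its rank at one of the points $f(0),f(1),\dots,f(nD)$.
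\end{theorem}

\begin{proof}
Start with the zero curve and apply Proposition~\ref{st:slow} $O(\ell^2)$ times. Each step adds $O(\ell^2)$ to $\log D$, so we reach strength $2^e$ with $e=\ell^2$ and $(\log D)/e=O(\ell^2)$.

Now apply Proposition~\ref{st:fast} until $e>\log n$. A step replaces $e$ and $D$ with values $e'$ and $D'$ satisfying
\[
2e\ge e'=2e-12\lceil e/\ell\rceil\ge2e\Big(1-\frac{12}\ell\Big),\qquad
\frac{\log D'}{e'}\le\Big(1-\frac{12}\ell\Big)^{-1}\Big(\frac{\log D}e+13\ell\Big).
\]
There are at most $2\ell$ steps, and $(1-12/\ell)^{-2\ell}$ is bounded. Hence we still have $(\log D)/e=O(\ell^2)$ at the end, and $\log D=O(\ell^2\log n)$. The final strength exceeds $n$, so no rank is lost. In both propositions, the new curve is given by an explicit formula that can be expanded in time polynomial in $n$ and in the new size. The last claim holds because the minors of $A(f(t))$ have degree at most $nD$.
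\end{proof}

\begin{theorem}\label{st:rep}
Let $V_1,\dots,V_N$ be subspaces of $\Q^k$, given by integer bases with entries of absolute value at most $2^b$, where $b\ge1$. Put $n=kN$. One can compute deterministically, in time $n^{O((\log\log n)^2)}\,b^{O(1)}$, an integer matrix and an integer $p_0$ such that the matrix represents the induced matroid over $\Q$ and over $\F_p$ for every prime $p>p_0$.
\end{theorem}

\begin{proof}
Let column $e$ of $A(x)$ be the linear combination of the basis of $V_e$ with its own variables as coefficients. This is a read-once matrix in at most $n$ variables, and it represents the induced matroid over $\Q(x)$. Theorem~\ref{st:main} applies to every set of its columns, so $A(f(t))$ is a representation over $\Q(t)$. Put
\[
\beta=k!\,(k\,2^{b+D})^k+2.
\]
Every minor of $A(f(t))$ is an integer polynomial of degree at most $kD$, and the absolute values of its coefficients add up to at most $\beta-2$. If it is not the zero polynomial, then its value at $\beta$ is nonzero by Cauchy's bound on the roots, and it is less than $p_0=\beta^{kD+1}$ in absolute value. The required matrix is $A(f(\beta))$.
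\end{proof}

As explained in the introduction, this covers every multi-uniform matroid that is given with a rational representation of its polymatroid, whatever the number of clonal classes. It also covers the union of matroids given by rational representations, for which $V_e$ is the direct sum of the lines representing $e$.

\begin{corollary}\label{st:trans}
One can compute deterministically, in time $N^{O((\log\log N)^2)}$, an $N\times N$ integer matrix $G$ and an integer $p_0$ with the following property. For every bipartite graph with at most $N$ vertices on each side, replacing with zero the entries of $G$ that do not correspond to edges gives a representation of its transversal matroid, over $\Q$ and over $\F_p$ for every prime $p>p_0$. Consequently, a gammoid given by a directed graph on $N$ vertices can be represented over $\Q$ in time $N^{O((\log\log N)^2)}$, and over $\F_p$ with an additional factor polynomial in $\log p$.
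\end{corollary}

\begin{proof}
Use one variable for each entry. The curve $f$ and the integer $\beta$ in the previous proof do not depend on the graph. A gammoid is a restriction of the dual of a transversal matroid on the vertex set, whose presentation is read off from the directed graph~\cite{IP}. The dual is represented by Gaussian elimination.
\end{proof}

Our last result gives polynomial time when the dimension is somewhat smaller than the ground set. It uses the fact that a limit of determinants of read-once matrices is again the determinant of a read-once matrix~\cite{CGGR}. Precisely, if such a determinant over $\K(z)$ has coefficients that are regular at $z=0$, then its value at $z=0$ is such a determinant over $\K$.

\begin{corollary}\label{st:lowrank}
If $k\le N^{1/(\log\log N)^2}$, then a representation as in Theorem~\ref{st:rep} can be found in time polynomial in $N$ and $b$. This applies in particular to the transversal matroids of rank at most $N^{1/(\log\log N)^2}$.
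\end{corollary}

\begin{proof}
It is enough to construct a curve of polynomial size that preserves the nonzero minors of the matrix $A(x)=\sum x_iA_i$ in the proof of Theorem~\ref{st:rep}. Let $Q$ be such a minor. Let $Q_0$ be the coefficient of the lowest power of $z$ in $Q(zx_1,z^2x_2,\dots,z^nx_n)$. It is the determinant of a read-once matrix.

Let $J$ be the set of those $i$ such that $A_i$ is not a linear combination of $A_1,\dots,A_{i-1}$ on the submatrix defining $Q$. Then $|J|\le k^2$. If $i\notin J$, then $\partial Q/\partial x_i$ is a linear combination of the derivatives $\partial Q/\partial x_j$ with $j<i$. So, in any monomial of $Q$ containing $x_i$, we can replace $x_i$ with some earlier variable and obtain another monomial of $Q$. Hence $Q_0$ involves only the variables in $J$.

Let $q$ be the least power of $2$ exceeding $k^4\log n$, and let $f$ be the curve of Theorem~\ref{st:main} with $q$ coordinates, indexed by $\F_q$. Its size is polynomial in $N$, because $\log q=O(\log N/(\log\log N)^2)$. By~(\ref{eq:hash}), there is $a\in\F_q$ such that $i\mapsto\varphi_i(a)$ is injective on $J$. Then $Q$ does not vanish at $x_i=z^if_{\varphi_i(a)}(t)$. Interpolate over the $q$ values of $a$ with a third variable. Finally, eliminate two of the three variables by Lemma~\ref{st:basic}, with $d>\Delta$ each time. For the last claim, recall that a transversal matroid of rank $k$ has a presentation with $k$ sets, which is found from a maximum matching.
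\end{proof}

\begin{thebibliography}{99}

\bibitem{BPWX}
{\sc S. Ball, C. Padr\'o, Z. Weiner, and C. Xing},
{\em On the representability of the bi-uniform matroid},
arXiv:1407.7283.

\bibitem{BDWY}
{\sc B. Barak, Z. Dvir, A. Wigderson, and A. Yehudayoff},
{\em Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes},
in Proc. STOC 2011.

\bibitem{Bri89}
{\sc E.~F. Brickell},
{\em Some ideal secret sharing schemes},
J. Combin. Math. Combin. Comput., 9 (1989), pp.~105--113.

\bibitem{CLSSW}
{\sc D. Chakrabarty, Y.~T. Lee, A. Sidford, S. Singla, and S.~C. Wong},
{\em Faster matroid intersection},
arXiv:1911.10765.

\bibitem{CGGR}
{\sc A. Chatterjee, S. Ghosh, R. Gurjar, and R. Raj},
{\em Border complexity of symbolic determinant under rank one restriction},
in Proc. CCC 2023.

\bibitem{CGGRT}
{\sc A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, and T. Thierauf},
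{\em Bipartite matching is in NC},
preprint, 2026.

\bibitem{CTL}
{\sc Q. Chen, C. Tang, and Z. Lin},
{\em Efficient explicit constructions of multipartite secret sharing schemes},
IEEE Trans. Inform. Theory, 68 (2022).

\bibitem{Edm}
{\sc J. Edmonds},
{\em Submodular functions, matroids, and certain polyhedra},
in Combinatorial Structures and Their Applications, Gordon and Breach, New York, 1970, pp.~69--87.

\bibitem{FMP}
{\sc O. Farr\`as, J. Mart\'{\i}-Farr\'e, and C. Padr\'o},
{\em Ideal multipartite secret sharing schemes},
J. Cryptology, 25 (2012), pp.~434--463.

\bibitem{FGT}
{\sc S. Fenner, R. Gurjar, and T. Thierauf},
{\em Bipartite perfect matching is in quasi-NC},
in Proc. STOC 2016.

\bibitem{Fla}
{\sc H. Flanders},
{\em On spaces of linear transformations with bounded rank},
J. London Math. Soc., 37 (1962), pp.~10--16.

\bibitem{Fra}
{\sc A. Frank},
{\em A weighted matroid intersection algorithm},
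J. Algorithms, 2 (1981), pp.~328--336.

\bibitem{GGMS}
{\sc I.~M. Gelfand, R.~M. Goresky, R.~D. MacPherson, and V.~V. Serganova},
{\em Combinatorial geometries, convex polyhedra, and Schubert cells},
Adv. Math., 63 (1987), pp.~301--316.

\bibitem{GLMPSZ}
{\sc R. Gurjar, D. Lokshtanov, P. Misra, F. Panolan, S. Saurabh, and M. Zehavi},
{\em Quasipolynomial-time deterministic kernelization and (gammoid) representation},
in Proc. MFCS 2025, LIPIcs, vol.~345, pp.~54:1--54:17.

\bibitem{GT}
{\sc R. Gurjar and T. Thierauf},
{\em Linear matroid intersection is in quasi-NC},
in Proc. STOC 2017.

\bibitem{Gur}
{\sc L. Gurvits},
{\em Classical complexity and quantum entanglement},
J. Comput. System Sci., 69 (2004), pp.~448--484.

\bibitem{IP}
{\sc A.~W. Ingleton and M.~J. Piff},
{\em Gammoids and transversal matroids},
J. Combin. Theory Ser. B, 15 (1973), pp.~51--68.

\bibitem{KVV}
{\sc R. Kannan, S. Vempala, and A. Vetta},
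{\em On clusterings: good, bad and spectral},
J. ACM, 51 (2004), pp.~497--515.

\bibitem{Kar}
{\sc D.~R. Karger},
{\em Random sampling and greedy sparsification for matroid optimization problems},
Math. Program., 82 (1998), pp.~41--81.

\bibitem{KN}
{\sc G. Kempf and L. Ness},
{\em The length of vectors in representation spaces},
in Algebraic Geometry, Lecture Notes in Math., vol.~732, Springer, Berlin, 1979, pp.~233--243.

\bibitem{KK}
{\sc T. Koana and S. Kumabe},
{\em A deterministic polynomial kernel for odd cycle transversal},
arXiv:2609.29141.

\bibitem{LMPSZ}
{\sc D. Lokshtanov, P. Misra, F. Panolan, S. Saurabh, and M. Zehavi},
{\em Quasipolynomial representation of transversal matroids with applications in parameterized complexity},
in Proc. ITCS 2018, LIPIcs, vol.~94, article~32.

\bibitem{LZ}
{\sc A. Lubotzky and E. Zelmanov},
{\em Dimension expanders},
J. Algebra, 319 (2008), pp.~730--738.

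\bibitem{Pad}
{\sc C. Padr\'o},
{\em Efficient representation of lattice path matroids},
arXiv:2310.10489.

\bibitem{Tas07}
{\sc T. Tassa},
{\em Hierarchical threshold secret sharing},
J. Cryptology, 20 (2007), pp.~237--264.

\end{thebibliography}
\end{document}
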